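# Surface energy and work function of crystals with Coulomb interactions in the reduced Hartree–Fock model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The surface energy and the work function are the two basic quantities attached to a crystal face. For models with quantum orbitals and Coulomb interactions, the thermodynamic limit of a finite crystal has so far been established only at the order of the volume. In this article we obtain the surface order in the reduced Hartree–Fock model, with point nuclei and at zero temperature. We first show that the energy of the neutral cluster cut out by a domain $L\Omega$ is the bulk energy plus $L^2\int_{\partial\Omega}\sigma(\nu)\,dS+o(L^2)$, where $\sigma$ is a continuous function of the normal. The crystal may be a metal or an insulator, its cell may carry a dipole, and the surface may be curved or irrational. For convex polyhedra with rational faces the remainder is $O(L\log L)$. We next prove that, for a crystal without a gap, the ionization energy converges to the average of a face-dependent work function with respect to the equilibrium measure of $\Omega$.

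**Contents.** 1. Introduction. 2. A reduced Hartree–Fock description of crystals and clusters. 3. The surface of a crystal as a junction with the vacuum. 4. Proofs of the results.

## 1 Introduction

### 1.1 Physical background and mathematical models

The surface energy governs the cleavage and the equilibrium shape of a crystal. The work function is the energy needed to extract an electron through a face. Both have been computed in mean-field theory since the work of Lang and Kohn [22]. Such computations presuppose that the energy of a large cluster is a volume term plus a local surface term, and that its ionization energy has a limit.

With Coulomb forces this is far from clear. A surface charge of order one per unit area has an energy of the order of the volume. A stack of cells carrying a dipole produces such a charge [29], unless electrons cross the whole sample to compensate it. Different faces have different work functions [27], so that even a neutral crystal is surrounded by a macroscopic potential [17]. Finally, the density matrix of a metal at zero temperature does not decay exponentially.

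The volume term is well understood. We refer to [24, 8] for Thomas–Fermi type models, to [11, 16] for the many-body problem, and to [15] for a survey. For the reduced Hartree–Fock (rHF) model [28], the closest earlier result is that of Catto, Le Bris and Lions [9]. They identified the limit of the energy per cell, with a remainder which is only known to be small compared with the volume. Later work on rHF crystals concerns systems without a boundary: local defects [5, 23], supercells [13] and random crystals [6].

Films and half-spaces have been studied in Thomas–Fermi–von Weizsäcker theory [2, 3], where perturbations are screened exponentially [25]. In rHF theory, planar geometries have been treated for nuclear densities which are constant in two directions [4, 14]. For non-interacting electrons in a box, the surface term is given by two-term Weyl asymptotics [12]. To our knowledge, neither the surface energy nor the work function has been shown to exist for an rHF crystal.

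In this article we prove both. Like Cao [7], we view a surface as a junction with the vacuum, and our cut-off argument resembles the treatment in [7] of the junction of two insulating wires. There, two periodic mean fields are glued with a cut-off function. The result solves Poisson's equation for a fictitious nuclear density, and convexity shows that the final answer does not depend on the cut-off. For wires, the fictitious charge has finite Coulomb energy and a spectral gap localizes the error. A surface is infinitely extended and we assume no gap. We therefore spread the cut-off over a large length $\ell$, and show that the fictitious charge then costs $O(1/\ell)$ per unit area.

### 1.2 Summary of main results

In Section 2 we describe finite clusters, the perfect crystal and the vacuum as solutions of the same equations. Their potentials are bounded independently of the size of the system (Proposition 2.2).

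In Section 3 we consider the set $\Lambda_L$ of lattice points in $L\Omega$. The gluing estimate is Proposition 3.2. From it we deduce in Theorem 3.3 that the energy of the neutral cluster satisfies
$$E(\Lambda_L)=I_{\rm per}|\Lambda_L|+L^2\int_{\partial\Omega}\sigma(\nu)\,dS+o(L^2).$$
Theorem 3.4 improves the remainder to $O(L\log L)$ for rational convex polyhedra. In Theorem 3.7 we prove that, for a crystal without a gap, removing $q=O(L)$ electrons costs
$$q\int_{\partial\Omega}\Phi(\nu)\,d\omega_\Omega+\frac{q^2}{2L\,{\rm Cap}(\Omega)}+o(q).$$
Here $\Phi$ is the work function, $\omega_\Omega$ the equilibrium measure and ${\rm Cap}(\Omega)$ the capacity. All proofs are gathered in Section 4.

## 2 A reduced Hartree–Fock description of crystals and clusters

We write $D(f,g)=\iint f(x)g(y)|x-y|^{-1}dx\,dy$ and $t_\pm=\max(\pm t,0)$. The density of a locally trace-class operator $A$ is denoted by $\rho_A$. Electrons have $n_{\rm s}\in\{1,2\}$ spin states. Densities are summed over the spin, which is otherwise omitted from the notation.

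### 2.1 Mathematical preliminaries

**Integration by parts.** Let $\dot H^1=\{f\in L^6(\mathbb R^3):\nabla f\in L^2\}$. Suppose that $F,G\in\mathbb R+\dot H^1$, that $F$ is bounded, and that $\Delta G\in L^1$ has integral zero. Then
$$\int\nabla F\cdot\nabla G=-\int F\Delta G.\tag{2.1}$$
Indeed, the constant part of $F$ does not contribute. The other part is the limit, in $\dot H^1$ and almost everywhere, of a uniformly bounded sequence of test functions.

**Equilibrium measure.** Let $\Omega$ be a bounded Lipschitz open set with connected exterior. Denote by $\omega_\Omega$ the probability measure on $\partial\Omega$ which minimizes $D(\omega,\omega)$, and by $1/{\rm Cap}(\Omega)$ the minimum. We use the theorems of Hunt–Wheeden [20] and Dahlberg [10], transported to the exterior of $\Omega$ by a Kelvin transform. They state that $\omega_\Omega$ is equivalent to the surface measure $dS$, and that a bounded harmonic function $v$ on $\mathbb R^3\setminus\overline\Omega$ has non-tangential limits $v^*$ almost everywhere. Moreover, if the mean of $v$ on large spheres $\{|x|=r\}$ is $c-\kappa/r$, then
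$$c=\int_{\partial\Omega}v^*\,d\omega_\Omega+\frac{\kappa}{{\rm Cap}(\Omega)}.\tag{2.2}$$

### 2.2 Clusters, the perfect crystal and the vacuum

**Nuclei.** Let $\mathcal R\subset\mathbb R^3$ be a lattice and $\Gamma$ a fundamental parallelepiped centered at $0$. The motif consists of finitely many point nuclei of charges $z_a>0$ at positions $y_a$, the points $k+y_a$ with $k\in\mathcal R$ being distinct. We set $Z=\sum_a z_a$.

Fix a smooth radial probability density $g$, supported in a ball so small that its translates by the points $k+y_a$ are disjoint. For $\Lambda\subset\mathcal R$, define
$$\mu_\Lambda=\sum_{k\in\Lambda,\,a}z_a\,g(\cdot-k-y_a),\qquad u_\Lambda=\sum_{k\in\Lambda,\,a}z_a\Big(g*\frac1{|\cdot|}-\frac1{|\cdot|}\Big)(\cdot-k-y_a).$$
By Newton's theorem each term of $u_\Lambda$ has compact support. We fix $r_0$ such that $B(0,r_0)$ contains $\overline\Gamma$ and the supports of $\mu_{\{0\}}$ and $u_{\{0\}}$.

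**Finite clusters.** For finite $\Lambda$, the rHF energy of a density matrix $0\le\gamma\le1$ is
$$\mathcal E_\Lambda(\gamma)={\rm Tr}\big((-\tfrac12\Delta+u_\Lambda)\gamma\big)+\tfrac12D(\rho_\gamma-\mu_\Lambda,\rho_\gamma-\mu_\Lambda)-|\Lambda|e_{\rm self},$$
where $e_{\rm self}=\frac12D(g,g)\sum_az_a^2$. This is exactly the energy with point nuclei, their repulsion included, and it does not depend on $g$. Let $E(\Lambda,q)$ be its infimum under the constraint ${\rm Tr}\,\gamma=Z|\Lambda|-q$, and $E(\Lambda)=E(\Lambda,0)$.

For $0\le q<Z|\Lambda|$ the infimum is attained [28, 5]. Every minimizer solves (2.3) below with
$$U=(\rho_\gamma-\mu_\Lambda)*|\cdot|^{-1}-\epsilon_F,$$
for some Fermi level $\epsilon_F\le0$. Since $\rho_\gamma\in L^1\cap L^3$, the function $U$ is continuous and tends to $-\epsilon_F$ at infinity.

**Definition 2.1 (Equilibrium state).** An equilibrium state on $\Lambda\subset\mathcal R$ is a pair $(\gamma,U)$, with $U$ real and bounded, such that
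$$H=-\tfrac12\Delta+u_\Lambda+U,\qquad \mathbb 1_{(-\infty,0)}(H)\le\gamma\le\mathbb 1_{(-\infty,0]}(H),\qquad-\Delta U=4\pi(\rho_\gamma-\mu_\Lambda).\tag{2.3}$$
We write $\rho=\rho_\gamma$, and denote by $b\le0$ the density of $H\gamma=-H_-$. The energy density of the state is
$$e=b-U\rho+\frac1{8\pi}|\nabla U|^2 .$$

For a ground state of a finite cluster, $\int e=E(\Lambda,q)+|\Lambda|e_{\rm self}$. The vacuum is the state $(0,0)$ on $\Lambda=\emptyset$.

**The perfect crystal.** The periodic rHF problem provides a periodic equilibrium state $(\gamma_{\rm per},U_{\rm per})$ on $\mathcal R$, with $\gamma_{\rm per}=\mathbb 1_{(-\infty,0)}(H_{\rm per})$; see [9] and [5, Theorem 1]. These references consider special lattices and motifs. Their argument (direct method, convexity, and absence of eigenvalues [26, Theorem XIII.100]) applies here because $u_{\mathcal R}$ is periodic and locally square integrable. The energy per cell is $I_{\rm per}=\int_\Gamma e_{\rm per}-e_{\rm self}$.

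**Proposition 2.2 (Uniform bounds).**

1. *If $U$ is bounded and $U\ge-K$, the density of $\mathbb 1_{(-\infty,1]}(-\frac12\Delta+u_\Lambda+U)$ is bounded by a constant depending only on $K$ and on the crystal.*
2. *For every $\kappa_0\ge0$ there is $K$ such that $\|U\|_\infty\le K$ for all ground states of all finite clusters with $0\le q\le\min(\kappa_0|\Lambda|^{1/3},Z|\Lambda|/2)$.*

The proof is given in Section 4.1. From now on we fix $\kappa_0$ and such a $K\ge\|U_{\rm per}\|_\infty$. A *state* means an equilibrium state with $\|U\|_\infty\le K$. The functions $\rho$, $b$ and $\Delta U$, hence also $\nabla U$ and $e$, are bounded uniformly over all states.

## 3 The surface of a crystal as a junction with the vacuum

### 3.1 Mathematical description of the surface

A unit vector is called rational if it is parallel to a vector of the reciprocal lattice. We denote by $\nu$ the outer normal of $\Omega$, and set $\Lambda_L=\mathcal R\cap L\Omega$.

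**Assumption 1.** The set $\Omega$ is bounded, open and Lipschitz. Its boundary is $C^2$ outside a closed set $S$ of zero area. At almost every boundary point, either $\nu$ is irrational or $\partial\Omega$ is flat in a neighborhood.

Lipschitz polyhedra and strictly convex $C^2$ domains satisfy this assumption. So does almost every rotation of a given $C^2$ domain. The last condition excludes boundaries which graze a lattice plane on a set of positive area without being flat.

Near its surface, $\Lambda_L$ looks like a half-crystal $\mathcal R_{\nu,t}=\{k\in\mathcal R:k\cdot\nu<t\}$. Call $F$ a *surface observable* of range $R$ if $F(\Lambda)$ depends only on $\Lambda\cap B(0,R)$, and vanishes when this set is empty or equal to $\mathcal R\cap B(0,R)$. Define
$$\overline F(\nu)=\frac1{|\Gamma|}\int_{\mathbb R}F(\mathcal R_{\nu,t})\,dt .$$

**Lemma 3.1.** *The function $\overline F$ is continuous. Under Assumption 1, for every continuous $\varphi$,*
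$$\lim_{L\to\infty}\frac1{L^2}\sum_{k\in\mathcal R}\varphi(k/L)F(\Lambda_L-k)=\int_{\partial\Omega}\varphi\,\overline F(\nu)\,dS .$$

The proof is given in Section 4.2. After averaging over translations of the lattice, formulas of this type are known in stereology [21].

### 3.2 Reference state and fictitious nuclear density

We say that $\Lambda_1$ and $\Lambda_2$ *agree on* a set $A\subset\mathbb R^3$ if they have the same points within distance $r_0$ of $A$. Consider two states whose sets agree on the support of a cut-off function $0\le\chi\le1$. In analogy with [7], we form the reference density matrix and the reference field
$$\gamma_\chi=\chi\gamma_1\chi+\sqrt{1-\chi^2}\,\gamma_2\sqrt{1-\chi^2},\qquad \mathbf F_\chi=\chi^2\nabla U_1+(1-\chi^2)\nabla U_2 .$$
They satisfy Gauss's law with a fictitious nuclear density:
$$-{\rm div}\,\mathbf F_\chi=4\pi(\rho_{\gamma_\chi}-\mu_{\Lambda_2}-\eta_\chi),\qquad\eta_\chi=\frac1{4\pi}\nabla(\chi^2)\cdot\nabla(U_1-U_2).\tag{3.1}$$
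We never estimate the Coulomb energy of $\eta_\chi$. By convexity only the work $\int U_2\eta_\chi$ enters, and $U_2$ is bounded. This leads to the following estimate.

**Proposition 3.2 (Cost of a junction).** *Let $\chi$ be real, Lipschitz and compactly supported. For two states whose sets agree on ${\rm supp}\,\chi$,*
$$\Big|\int\chi^2(e_1-e_2)\Big|+\frac1{16\pi}\int\chi^2|\nabla(U_1-U_2)|^2\le C\int|\nabla\chi|^2 .\tag{3.2}$$
*For ground states of finite neutral clusters, the vacuum included, it suffices that $\chi$ be constant outside a compact set.*

The proof is given in Section 4.3.

### 3.3 Existence of the surface energy

The excess energy of a state on $\Lambda$ is the signed measure
$$\mathfrak m=e(x)\,dx-(I_{\rm per}+e_{\rm self})\sum_{k\in\Lambda}\delta_k .$$
Its variation on unit balls is uniformly bounded, and the first term of (3.2) equals $|\mathfrak m_1(\chi^2)-\mathfrak m_2(\chi^2)|$. The measure $\mathfrak m_{\rm per}$ of the perfect crystal has mass zero per cell.

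For each finite $\Lambda$ we choose a neutral ground state, with potential $U_\Lambda$ and excess energy $\mathfrak m_\Lambda$. Then $\mathfrak m_\Lambda(1)=E(\Lambda)-I_{\rm per}|\Lambda|$.

**Theorem 3.3 (Surface energy).** *For every crystal there is a continuous function $\sigma:\mathbb S^2\to\mathbb R$ with the following property. If $\Omega$ satisfies Assumption 1, and $\varphi$ is smooth and constant outside a compact set, then*
$$\lim_{L\to\infty}L^{-2}\,\mathfrak m_{\Lambda_L}\big(\varphi(\cdot/L)\big)=\int_{\partial\Omega}\varphi\,\sigma(\nu)\,dS .\tag{3.3}$$
*In particular,*
$$E(\Lambda_L)=I_{\rm per}|\Lambda_L|+L^2\int_{\partial\Omega}\sigma(\nu)\,dS+o(L^2).$$

**Theorem 3.4 (Polyhedra).** *If $\Omega$ is a bounded convex polyhedron whose faces $f$ have rational normals $\nu_f$, then*
$$E(\Lambda_L)=I_{\rm per}|\Lambda_L|+L^2\sum_f|f|\,\sigma(\nu_f)+O(L\log L).$$

These theorems are proved in Sections 4.4 and 4.5. Neither requires an assumption on the spectrum of $H_{\rm per}$ or on the dipole moment of the cell.

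### 3.4 Existence of the work function

**Assumption 2.** The crystal has no gap at the Fermi level: for every $s>0$, the spectrum of $H_{\rm per}$ meets both $(-s,0)$ and $(0,s)$.

The number of electrons per cell below a gap is a multiple of $n_{\rm s}$. Assumption 2 therefore holds automatically when $n_{\rm s}=2$ and $Z$ is odd. Two lemmas control the potential on the two sides of the surface.

**Lemma 3.5 (Pinning of the Fermi level).** *Under Assumption 2, let $0<s<1$ and let $\theta$ be Lipschitz and compactly supported. Every state whose set agrees with $\mathcal R$ on ${\rm supp}\,\theta$ satisfies*
$$\int\theta^2\big(|U-U_{\rm per}|-2s\big)_+^2\le C_s\int|\nabla\theta|^2 .$$

**Lemma 3.6 (Electrons in the vacuum).** *If the set of a state agrees with $\emptyset$ on $B(x,\ell)$, with $\ell\ge1$, then*
$$U(x)\ge-C\ell^{-4/5},\qquad\int_{B(x,\ell/8)}\rho\le C\ell^{1/5}.$$

The proofs are given in Sections 4.6 and 4.7. Lemma 3.6 is a rough analogue of the exterior estimates for atoms in [28].

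**Theorem 3.7 (Work function).** *Under Assumption 2 there is a continuous function $\Phi:\mathbb S^2\to[0,\infty)$ with the following property. Let $\Omega$ satisfy Assumption 1 and have a connected exterior, and let $\kappa_1>0$. As $L\to\infty$, uniformly for $0\le q\le\kappa_1L$, the Fermi levels of the cluster $\Lambda_L$ with charge $q$ satisfy*
$$-\epsilon_F=\int_{\partial\Omega}\Phi(\nu)\,d\omega_\Omega+\frac q{L\,{\rm Cap}(\Omega)}+o(1),\tag{3.4}$$
*and*
$$E(\Lambda_L,q)-E(\Lambda_L)=q\int_{\partial\Omega}\Phi(\nu)\,d\omega_\Omega+\frac{q^2}{2L\,{\rm Cap}(\Omega)}+q\,o(1).\tag{3.5}$$
*In particular, the ionization energy $E(\Lambda_L,1)-E(\Lambda_L)$ converges to $\int\Phi(\nu)\,d\omega_\Omega$.*

The proof, in Section 4.8, identifies $\Phi(\nu)$ as the macroscopic potential just outside a face of normal $\nu$, measured from the Fermi level. This is the usual physical definition of the work function.

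**Remark 3.8.** We make no claim about the ionization energy of insulators, where a single state bound to a corner could fix the highest occupied level. We expect the logarithm in Theorem 3.4 to be present when adjacent faces have different work functions, but we do not prove this.

## 4 Proofs of the results

Constants may depend on the crystal, on $K$, on $\Omega$ and on fixed test functions. They never depend on $L$, $\ell$ or $h$.

We first record a local form of the variational principle. Let $H_1,H_2$ be the Hamiltonians of two states whose sets agree on the support of a real, Lipschitz, compactly supported $\chi$. Let $\gamma_1$ be any operator commuting with $H_1$ such that $0\le\gamma_1\le\mathbb 1_{(-\infty,1]}(H_1)$. Denote by $\rho_1$ and $b_1$ the densities of $\gamma_1$ and $H_1\gamma_1$. Then
$$\int\chi^2b_2\le\int\chi^2\big(b_1+(U_2-U_1)\rho_1\big)+\frac12\int|\nabla\chi|^2\rho_1 .\tag{4.1}$$
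To see this, let $\phi_j=\gamma_1^{1/2}f_j$, where $(f_j)$ is an orthonormal basis. The IMS formula reads
$$\langle\chi\phi_j,H_2\chi\phi_j\rangle={\rm Re}\langle\chi\phi_j,\chi H_1\phi_j\rangle+\int\big(\chi^2(U_2-U_1)+\tfrac12|\nabla\chi|^2\big)|\phi_j|^2 .$$
The right sides sum to the right side of (4.1). The left sides sum to at least
$$-\|(H_2)_-^{1/2}\chi\gamma_1^{1/2}\|_{\mathfrak S_2}^2\ge-\|(H_2)_-^{1/2}\chi\|_{\mathfrak S_2}^2=\int\chi^2b_2 .$$
For a single state, the same formula, the positivity of the kinetic energy and $b\le0$ give
$$\int\chi^2U\rho\le\frac12\int|\nabla\chi|^2\rho\qquad\text{if }u_\Lambda=0\text{ on }{\rm supp}\,\chi .\tag{4.2}$$
For ground states of finite clusters all traces are finite, so both inequalities hold for every bounded Lipschitz $\chi$.

### 4.1 Proof of Proposition 2.2

**Bound on the density.** The potentials $u_\Lambda$ are uniformly locally in $L^2$. They are therefore $\Delta$-bounded with relative bound zero, uniformly in $\Lambda$ [26, Theorem XIII.96]. Hence there is $C_0\ge0$ such that $T=-\frac12\Delta+u_\Lambda+C_0\ge1$, and $T^{-1}$ is uniformly bounded from $L^2$ to $H^2\subset L^\infty$.

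Let $\lambda=C_0+K$. Trotter's formula gives $|(H+\lambda)^{-1}f|\le T^{-1}|f|$. Thus $(H+\lambda)^{-1}$ is uniformly bounded from $L^2$ to $L^\infty$, which means that $(H+\lambda)^{-2}$ has a uniformly bounded density. Item 1 follows from $\mathbb 1_{(-\infty,1]}(H)\le(\lambda+1)^2(H+\lambda)^{-2}$.

**Lower bound on the potential.** Suppose that $\inf U=-M<0$. Since the limit of $U$ at infinity is non-negative, the infimum is attained at a point $x_0$. Green's formula in $B_r=B(x_0,r)$ gives
$$\frac1{4\pi r^2}\int_{\partial B_r}(U+M)+\int_{B_r}\Big(\frac1{|y-x_0|}-\frac1r\Big)\rho=\int_{B_r}\Big(\frac1{|y-x_0|}-\frac1r\Big)\mu_\Lambda\le Cr^2 .$$
Both terms on the left are non-negative. Using all $r\le2$, we find $\int_{B_1}(U+M)\le C_1$ and $\int_{B_1}\rho\le C_1$.

Fix $n>2C_1$ orthonormal functions in $C_c^\infty(B(0,1))$, and let $f_i$ be their translates by $x_0$. The operator $H+M+C_0$ is non-negative, so it dominates $M\mathbb 1_{[0,\infty)}(H)\ge M(1-\gamma)$. Therefore
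$$M\big(1-\langle f_i,\gamma f_i\rangle\big)\le\langle f_i,Tf_i\rangle+\|f_i\|_\infty^2\int_{B_1}(U+M)\le C_2 .$$
If $M\ge2C_2$, then $\int_{B_1}\rho\ge\sum_i\langle f_i,\gamma f_i\rangle\ge n/2>C_1$, a contradiction. Hence $U\ge-2C_2$, and $\rho\le C$ by item 1.

**Upper bound on the potential.** We look for a subharmonic combination of $U$ and $\rho$, in the spirit of Benguria and Lieb [1]. Write $\gamma=\sum n_i|\phi_i\rangle\langle\phi_i|$, where the $\phi_i$ are eigenfunctions of $H$ with non-positive eigenvalues. Then $\sum n_i\|\phi_i\|_{H^2}^2<\infty$, so that $\rho\in W^{2,1}\cap H^1$. As in [18],
$$\Delta\rho\ge2\sum_in_i|\nabla\phi_i|^2+4(U+u_\Lambda)\rho .$$
We remove the Coulomb singularities with the factor used in [19]. Let $\alpha$ be the sum over the nuclei of the functions $-2z_a|x-k-y_a|$, each smoothly cut off outside a fixed small ball. Then $\alpha$, $\nabla\alpha$ and $\Delta\alpha-4u_\Lambda$ are uniformly bounded. Since
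$$2|\nabla\alpha\cdot\nabla\rho|\le2\sum_in_i|\nabla\phi_i|^2+2|\nabla\alpha|^2\rho,$$
the function $\tilde\rho=\exp(-\alpha)\rho$ satisfies
$$\Delta\tilde\rho\ge\big(4U+4u_\Lambda-\Delta\alpha-|\nabla\alpha|^2\big)\tilde\rho\ge(4U-C)\tilde\rho .$$

Set $\tau=q/(Z|\Lambda|)\le1/2$ and
$$G=U+\tilde\rho+\tau\,\mu_\Lambda*|\cdot|^{-1}.$$
As $\mu_\Lambda*|\cdot|^{-1}\le C|\Lambda|^{2/3}$, we have $0\le G-U\le C(1+\kappa_0)$. Moreover, $\Delta G=4\pi((1-\tau)\mu_\Lambda-\rho)+\Delta\tilde\rho$ is integrable with integral zero. For $A$ large enough, independently of $\Lambda$, we have $\Delta G\ge2\pi\mu_\Lambda$ on $\{G>A\}$.

Now (2.1) with $F=(G-A)_+$ gives $\int|\nabla F|^2\le0$, so $F$ is constant. If this constant were positive, $G$ would be constant and $0=\Delta G\ge2\pi\mu_\Lambda$, which is impossible. Hence $U\le G\le A$. ∎

### 4.2 Proof of Lemma 3.1

The function $t\mapsto F(\mathcal R_{\nu,t})$ is a step function supported in $[-R,R]$. Its jumps lie in the finite set $J_\nu=\{j\cdot\nu:j\in\mathcal R,\ |j|<R\}$. For $t\notin J_\nu$ its value is locally constant in $\nu$. Dominated convergence shows that $\overline F$ is continuous.

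**Planes.** We claim that, uniformly in $y\in\mathbb R^3$,
$$\lim_{r\to\infty}\frac1{\pi r^2}\sum_{|k-y|<r}F(\mathcal R_{\nu,(y-k)\cdot\nu})=\overline F(\nu).\tag{4.3}$$
If $\nu$ is irrational, no non-trivial character of $\mathbb R^3/\mathcal R$ is constant along $\nu^\perp$. By Weyl's equidistribution theorem, for every bounded interval $I$ and uniformly in $y$,
$$\#\{k:|k-y|<r,\ (y-k)\cdot\nu\in I\}=\pi r^2|I|/|\Gamma|+o(r^2).\tag{4.4}$$
This gives (4.3).

If $\nu$ is rational, then $\mathcal R\cdot\nu=p\mathbb Z$ for some $p>0$. Each lattice plane carries $p/|\Gamma|$ points per unit area, and the step function is constant on each interval $(np,(n+1)p]$. This gives (4.3) again.

**General domains.** Only the $O(L^2)$ sites within distance $R$ of $\partial(L\Omega)$ contribute. As $\Omega$ is Lipschitz, those with $k/L$ within distance $\varepsilon$ of $S$ number at most $C_RL^2$ times the area of the $2\varepsilon$-neighborhood of $S$ in $\partial\Omega$, for $L$ large. We may therefore assume that $\varphi$ vanishes near $S$.

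For a contributing site $k$, the area of $\partial(L\Omega)\cap B(k,r)$ is then $\pi r^2+O(R^2)+o(1)$ as $L\to\infty$. By Fubini's theorem, the normalized sum in the lemma equals
$$\int_{\partial\Omega}\varphi(x)A_{L,r}(x)\,dS(x),\qquad A_{L,r}(x)=\frac1{\pi r^2}\sum_{|k-Lx|<r}F(\Lambda_L-k),$$
up to an error which vanishes when $L\to\infty$ and then $r\to\infty$.

If $\partial\Omega$ is flat near $x$, then for large $L$ the quantity $A_{L,r}(x)$ is the average in (4.3) with $y=Lx$. If $\nu(x)$ is irrational, the two sums differ only at sites for which $(Lx-k)\cdot\nu$ is within $o(1)$ of $J_\nu$. These sites are negligible by (4.4). Hence, for almost every $x$,
$$\lim_{r\to\infty}\limsup_{L\to\infty}|A_{L,r}(x)-\overline F(\nu(x))|=0.$$
For fixed $r$ the functions $A_{L,r}$ are bounded, and $\limsup_L|A_{L,r}|$ is bounded independently of $r\ge1$. Fatou's lemma and dominated convergence conclude the proof. ∎

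### 4.3 Proof of Proposition 3.2

Let $W=U_1-U_2$, so that $-\Delta W=4\pi(\rho_1-\rho_2)$ on ${\rm supp}\,\chi$. Inequality (4.1) can be written
$$\int\chi^2\big[(b_1-U_1\rho_1)-(b_2-U_2\rho_2)\big]\ge\frac1{4\pi}\int\chi^2U_2\Delta W-\frac12\int|\nabla\chi|^2\rho_1 .$$
We integrate by parts, using (2.1) and neutrality when the support of $\chi$ is not compact:
$$\frac1{4\pi}\int\chi^2U_2\Delta W=-\frac1{4\pi}\int\chi^2\nabla U_2\cdot\nabla W-\int U_2\eta_\chi .$$
Since $|\nabla U_1|^2-|\nabla U_2|^2=|\nabla W|^2+2\nabla U_2\cdot\nabla W$, it follows that
$$\int\chi^2(e_1-e_2)\ge\frac1{8\pi}\int\chi^2|\nabla W|^2-\int U_2\eta_\chi-\frac12\int|\nabla\chi|^2\rho_1 .$$
By (3.1), the work of the fictitious charge satisfies
$$\Big|\int U_2\eta_\chi\Big|\le\frac1{16\pi}\int\chi^2|\nabla W|^2+\frac{K^2}\pi\int|\nabla\chi|^2 .$$
Hence $\int\chi^2(e_1-e_2)\ge\frac1{16\pi}\int\chi^2|\nabla W|^2-C\int|\nabla\chi|^2$. Exchanging the two states gives (3.2). ∎

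### 4.4 Proof of Theorem 3.3

By linearity we may assume $\varphi\ge1$. We write $\mathfrak m_L=\mathfrak m_{\Lambda_L}$ and take $2r_0<\ell\le L$.

**A partition of unity.** Let $\zeta\in C_c^\infty(B(0,1))$ be real and radial with $\int\zeta^2=1$. Set $\zeta_\ell=\ell^{-3/2}\zeta(\cdot/\ell)$ and $\psi_k=\mathbb 1_{\Gamma+k}*\zeta_\ell^2$. Then $\sum_k\psi_k=1$ and $\mathfrak m_{\rm per}(\psi_k)=0$. For any bounded function $c\ge0$, the Cauchy–Schwarz inequality gives
$$\Big|\nabla\sqrt{c*\zeta_\ell^2}\Big|^2\le c*|\nabla\zeta_\ell|^2\le C\|c\|_\infty\ell^{-2}.\tag{4.5}$$
The first inequality also shows that $\int|\nabla\sqrt{\psi_k}|^2\le C\ell^{-2}$.

Let $w=\sum_k\varphi(k/L)\psi_k$. Then $w\ge1$ and $|\nabla w|\le C/L$. Outside a ball $B(0,CL)$, $w$ is constant and equal to $\varphi(\cdot/L)$. The periodic function equal to $y-k$ on $\Gamma+k$ has mean zero, so its convolution with $\zeta_\ell^2$ is $O(1/\ell)$. Taylor's formula therefore gives $|w-\varphi(\cdot/L)|\le C((\ell L)^{-1}+\ell^2L^{-2})$, and
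$$|\mathfrak m_L(w)-\mathfrak m_L(\varphi(\cdot/L))|\le C(L^2/\ell+\ell^2L).\tag{4.6}$$

**Junctions with the crystal and with the vacuum.** Call $k$ a bulk site if $\mathcal R\cap B(k,2\ell)\subset\Lambda_L$, a vacuum site if $\Lambda_L\cap B(k,2\ell)=\emptyset$, and a surface site otherwise. Let $w_{\rm b}$ and $w_{\rm v}$ be the parts of the sum defining $w$ which come from bulk sites and vacuum sites.

The $4\ell$-neighborhood of $\partial(L\Omega)$ has volume at most $C\ell L^2$. Outside it, each of $w_{\rm b}$ and $w_{\rm v}$ is locally equal to $0$ or to $w$. By (4.5),
$$\int|\nabla\sqrt{w_{\rm b}}|^2+\int|\nabla\sqrt{w_{\rm v}}|^2\le C(L^2/\ell+L)\le CL^2/\ell .$$
We apply Proposition 3.2 with the perfect crystal and $\chi=\sqrt{w_{\rm b}}$, and then with the vacuum and $\chi=\sqrt{w_{\rm v}}$. This gives
$$|\mathfrak m_L(w_{\rm b})|+|\mathfrak m_L(w_{\rm v})|\le CL^2/\ell .\tag{4.7}$$

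**The surface layer.** Define a surface observable by $F_\ell(\Lambda)=\mathfrak m_{\Lambda\cap B(0,2\ell)}(\psi_0)$ if $\Lambda\cap B(0,2\ell)$ is neither empty nor equal to $\mathcal R\cap B(0,2\ell)$, and by $F_\ell(\Lambda)=0$ otherwise. At a surface site, Proposition 3.2 gives
$$|\mathfrak m_L(\psi_k)-F_\ell(\Lambda_L-k)|\le C\ell^{-2}.$$
There are at most $C\ell L^2$ such sites. With (4.6), (4.7) and Lemma 3.1 we obtain
$$\limsup_{L\to\infty}\Big|L^{-2}\mathfrak m_L(\varphi(\cdot/L))-\int_{\partial\Omega}\varphi\,\overline{F_\ell}(\nu)\,dS\Big|\le\frac C\ell .\tag{4.8}$$
By linearity this holds for every $\varphi$ as in the theorem.

**Independence of the cut-off.** Apply (4.8) to a unit cube having a face with normal $\nu$, and to a bump function supported near the center of that face. The constant is unchanged when the cube and the bump are rotated together. Hence
$$\|\overline{F_\ell}-\overline{F_{\ell'}}\|_{L^\infty(\mathbb S^2)}\le C(1/\ell+1/\ell').$$
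The continuous functions $\overline{F_\ell}$ thus converge uniformly to a function $\sigma$. Letting $\ell\to\infty$ in (4.8) proves (3.3). ∎

### 4.5 Proof of Theorem 3.4

**A periodic surface measure.** Fix a rational $\nu$, and write $x=x'+t\nu$ with $x'\in\nu^\perp$. The set $\mathcal R_{\nu,0}$ is invariant under the planar lattice $\mathcal R'=\mathcal R\cap\nu^\perp$, whose cell we denote by $\Gamma'$.

Take a vague limit point of $\mathfrak m_{\mathcal R_{\nu,0}\cap B(0,n)}$ as $n\to\infty$. Then take a vague limit point of its averages over the translations in $\mathcal R'\cap B(0,n)$. The resulting measure $\mathfrak m^\nu$ is $\mathcal R'$-periodic and has bounded variation on unit balls. Proposition 3.2 passes to these limits and averages, so that
$$|\mathfrak m(\chi^2)-\mathfrak m^\nu(\chi^2)|\le C\int|\nabla\chi|^2\tag{4.9}$$
for every state whose set agrees with $\mathcal R_{\nu,0}$ on the compact set ${\rm supp}\,\chi$.

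Define a measure on $\mathbb R$ by $m(I)=\mathfrak m^\nu(\Gamma'+I\nu)/|\Gamma'|$. Let $w$ be supported in a ball of radius $C\ell$, with $\ell\ge1$ and $|\nabla^2w|\le C\ell^{-2}$. The midpoint rule on the lattices $\mathcal R'$ and $\mathcal R$ gives
$$\Big|\mathfrak m^\nu(w)-\iint w(x'+t\nu)\,dm(t)\,dx'\Big|\le C\ell,\qquad|\mathfrak m_{\rm per}(w)|\le C\ell .\tag{4.10}$$

Call $\beta\in C^\infty(\mathbb R)$ a profile of scale $\ell$ if it is supported in $[-C\ell,C\ell]$, is constant on $[-c\ell,c\ell]$, and satisfies $|\beta^{(j)}|\le C\ell^{-j}$ for $j\le2$. We claim that
$$m(\beta)=\sigma(\nu)\beta(0)+O(1/\ell).\tag{4.11}$$

Suppose first that $\beta(0)=0$. Write $4\beta=(\beta+\beta_1)^2-(\beta-\beta_1)^2$, where $\beta_1$ is a profile which vanishes near $0$ and equals $1$ on ${\rm supp}\,\beta$. It therefore suffices to treat $\beta=\beta_2^2$ with $\beta_2(0)=0$. Take $\chi=\beta_2(t)\theta(x'/\ell)$, where $\theta$ is a fixed bump function. Apply (4.9) with the vacuum on $\{t>0\}$ and with the perfect crystal on $\{t<0\}$. Together with (4.10), this gives $\ell^2|m(\beta)|\le C\ell$.

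Summing over dyadic scales, we deduce (4.11) for all profiles, with some number $\sigma'$ in place of $\sigma(\nu)$. To identify it, apply (3.3) to a cube with a face in $\nu^\perp$ and to $\varphi=\theta(x')^2\beta(t)^2$, supported near the center of that face, with $\beta=1$ near $0$. By (4.9) and (4.10), the limit in (3.3) is $\sigma'\int\theta^2$. Hence $\sigma'=\sigma(\nu)$.

**A partition adapted to the edges.** Let $\varrho(x)$ be one plus the distance from $x$ to the edges of $L\Omega$. For a small $c>0$, take a Whitney partition $\sum_i\chi_i^2=1$. Here $\chi_i$ is supported in $B_i=B(x_i,\ell_i)$ with $\ell_i=c\varrho(x_i)$, the balls have bounded overlap, and $|\nabla^j\chi_i|\le C\ell_i^{-j}$ for $j\le2$.

For $A$ large, the sum $w_\infty$ of the $\chi_i^2$ with $|x_i|>AL$ vanishes near the cluster and satisfies $\int|\nabla\sqrt{w_\infty}|^2\le CL$. Comparison with the vacuum gives $|\mathfrak m_L(w_\infty)|\le CL$. The other balls satisfy
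$$\sum_i\ell_i\le C\int_{B(0,CL)}\varrho^{-2}\le CL\log L .$$
Those with $\ell_i$ below a fixed large constant number $O(L)$, and each contributes $O(1)$ to $\mathfrak m_L(1)$. A larger ball for which $2B_i$ misses $\partial(L\Omega)$ contributes $O(\ell_i)$, by Proposition 3.2 and (4.10).

If $c$ is small, each remaining ball $2B_i$ meets exactly one face $Lf$, and $L\Omega$ coincides with a half-space in $4B_i$. The corresponding half-crystal is a lattice translate of $\mathcal R_{\nu_f,0}$, whose plane $\{t=0\}$ lies within a bounded distance of $Lf$. Let $w_f$ be the sum of the $\chi_i^2$ attached to $f$. By (4.9) and (4.10),
$$\mathfrak m_L(w_f)=\iint w_f(x'+t\nu_f)\,dm(t)\,dx'+O(L\log L).$$
The inner integral vanishes unless $x'$ lies over $Lf$, and it is bounded where $\varrho(x')$ is bounded. Elsewhere over $Lf$, the function $t\mapsto w_f(x'+t\nu_f)$ is a profile of scale $\varrho(x')$ equal to $1$ near $0$. By (4.11),
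$$\mathfrak m_L(w_f)=L^2|f|\sigma(\nu_f)+O\Big(\int_{Lf}\varrho^{-1}dS\Big)+O(L\log L).$$
The last integral is $O(L\log L)$. Summing over the faces concludes the proof. ∎

### 4.6 Proof of Lemma 3.5

Let $W=U-U_{\rm per}$. For $|\lambda|<1$, let $\rho^\lambda$ and $b^\lambda$ be the densities of $\gamma^\lambda=\mathbb 1_{(-\infty,\lambda)}(H_{\rm per})$ and $H_{\rm per}\gamma^\lambda$. Let $\chi$ be Lipschitz and supported in ${\rm supp}\,\theta$. We use (4.1) twice, with $\gamma^\lambda$ as a trial state for $H$ and with $\gamma$ as a trial state for $H_{\rm per}$:
$$\int\chi^2b\le\int\chi^2(b^\lambda+W\rho^\lambda)+C\int|\nabla\chi|^2,\qquad\int\chi^2b^0\le\int\chi^2(b-W\rho)+C\int|\nabla\chi|^2 .$$
Poisson's equation gives
$$4\pi\int\chi^2W(\rho-\rho^0)=\int|\nabla(\chi W)|^2-\int W^2|\nabla\chi|^2\ge-C\int|\nabla\chi|^2 .$$
By the spectral theorem, $b^\lambda-b^0\le\lambda(\rho^\lambda-\rho^0)$ for both signs of $\lambda$. Combining these four inequalities,
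$$-\int\chi^2(W+\lambda)(\rho^\lambda-\rho^0)\le C\int|\nabla\chi|^2 .$$
Take $\lambda=\mp s$ and $\chi=\theta(\pm W-2s)_+$. Then
$$s\int\chi^2|\rho^{\mp s}-\rho^0|\le C\int|\nabla\chi|^2 .$$
By Assumption 2, the bounded periodic weight $|\rho^{\mp s}-\rho^0|$ is not identically zero. Poincaré's inequality on each cell therefore gives $\int\chi^2\le C_s\int|\nabla\chi|^2$. Finally, by Proposition 3.2,
$$\int|\nabla\chi|^2\le C\int|\nabla\theta|^2+2\int\theta^2|\nabla W|^2\le C\int|\nabla\theta|^2 .\qquad∎$$

### 4.7 Proof of Lemma 3.6

We may assume that $\ell$ is large. In $B(x,\ell)$ we have $-\Delta U=4\pi\rho$, so $U$ is superharmonic. Testing this equation with a cut-off function gives $\int_{B(x,\ell/2)}\rho\le C\ell$.

Let $y\in B(x,\ell/4)$ and $r\le\ell/4$. Let $f$ be a radial bump function on $B(y,r)$, normalized in $L^2$. Since $H\ge-H_-\ge-C\gamma$,
$$U(y)\ge\int f^2U\ge\langle f,Hf\rangle-Cr^{-2}\ge-C\int_{B(y,r)}\rho-Cr^{-2}.$$
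The function $U_-$ is subharmonic. Averaging over $y$ therefore gives $U_-(x)\le C(r^3\ell^{-2}+r^{-2})$. The choice $r=\ell^{2/5}$ proves the first estimate.

Applied at other centers, this estimate gives $U+\delta\ge0$ in $B(x,\ell/2)$, with $\delta=C\ell^{-4/5}$. Hence $U+\delta$ dominates the Green potential of $\rho$ in that ball. Setting $Q=\int_{B(x,\ell/8)}\rho$, we obtain
$$U\ge cQ/\ell-\delta\qquad\text{in }B(x,\ell/4).$$
If $cQ/\ell\le2\delta$, then $Q\le C\ell^{1/5}$. Otherwise we use (4.2) with a cut-off function equal to $1$ on $B(x,\ell/8)$ and supported in $B(x,\ell/4)$. This gives $cQ^2/(2\ell)\le C/\ell$, so that $Q\le C$. ∎

### 4.8 Proof of Theorem 3.7

We choose $\kappa_0$ so that Proposition 2.2 covers $0\le q\le\kappa_1L$ for large $L$. Consider any sequence $L\to\infty$ and any ground states $(\gamma_L,U_L)$ on $\Lambda_L$, with charges $q_L\le\kappa_1L$ and Fermi levels $-c_L$. Set $v_L=U_L(L\,\cdot)$. After extraction,
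$$c_L\to c\ge0,\qquad q_L/L\to\kappa,\qquad v_L\rightharpoonup v\ \text{ weakly-}*\text{ in }L^\infty .$$
By Lemma 3.6, $\Delta v_L$ has mass $O(L^{-4/5})$ on compact subsets of $\mathbb R^3\setminus\overline\Omega$. Hence $v$ is harmonic there. The same lemma shows that $v\ge0$ there.

The signed distance $d$ to $\partial\Omega$, positive outside $\Omega$, is $C^2$ in an open neighborhood of $\partial\Omega\setminus S$. Let $\theta$ be a test function supported in this neighborhood. For large $h$, define the layer average
$$J_{L,h}=\frac Lh\int_{\{h/L<d<2h/L\}}\theta\,v_L .$$

**The potential at a microscopic distance from the surface.** Let $R=h^2$ and $n_R=\#(\mathcal R\cap B(0,R))$. Define a surface observable of range $5R$ by
$$G_h(\Lambda)=\frac1{h\,n_R}\sum_{\substack{j\in\mathcal R,\ |j|<R\\h<{\rm dist}(j,\Lambda)<2h}}\int_{\Gamma+j}U_{\Lambda\cap B(0,5R)} .$$
We claim that there is $\varepsilon(h)\to0$ such that
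$$\limsup_{L\to\infty}\Big|J_{L,h}-\int_{\partial\Omega}\theta\,\overline{G_h}(\nu)\,dS\Big|\le C\varepsilon(h).\tag{4.12}$$

Let $G'_k$ be the quantity $G_h(\Lambda_L-k)$ with the potential of the truncated cluster replaced by $U_L(\cdot+k)$. Since $\Omega$ is Lipschitz, the distances to $\Lambda_L$ and to $L\Omega$ differ by a bounded amount. Exchanging the sums over $k$ and $j$, we obtain
$$L^{-2}\sum_k\theta(k/L)G'_k=J_{L,h}+O(1/h)+o(1)\qquad(L\to\infty).$$

At most $CRL^2$ sites $k$ contribute. Fix one of them, and let $W$ be the difference between $U_L$ and the potential of the cluster $\Lambda_L\cap B(k,5R)$ used in $G_h(\Lambda_L-k)$. Proposition 3.2 gives $\int_{B(k,3R)}|\nabla W|^2\le CR$.

For large $L$, the surface $\partial(L\Omega)\cap B(k,5R)$ lies within distance $1$ of a plane with outer normal $\nu$. Let $t$ be the signed distance to this plane. The cells appearing in $G'_k$ lie in
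$$T_+=B(k,2R)\cap\{h/2<t<3h\},\qquad|T_+|\le CR^2h .$$
Both clusters agree with $\mathcal R$ on the $h$-neighborhood of $T_-=T_+-5h\nu$. This neighborhood supports a cut-off function equal to $1$ on $T_-$, with Dirichlet integral at most $CR^2/h$. Lemma 3.5, applied to both states, and the Cauchy–Schwarz inequality give
$$\int_{T_-}|W|\le CR^2h\,(s+C_s/h).$$
Integrating along $\nu$, we also have
$$\int_{T_+}|W|\le\int_{T_-}|W|+5h\,|T_+|^{1/2}\|\nabla W\|_{L^2(B(k,3R))}\le CR^2h\,\varepsilon(h),$$
where
$$\varepsilon(h)=h^{-1/2}+\inf_{0<s<1}(s+C_s/h)\longrightarrow0 .$$
Hence $|G'_k-G_h(\Lambda_L-k)|\le C\varepsilon(h)/R$. Summing over $k$ and using Lemma 3.1 proves (4.12).

**From microscopic to macroscopic distances.** Let $p\in C^{1,1}(\mathbb R)$ vanish on $(-\infty,1]$ and satisfy $p''=\mathbb 1_{[1,2]}$. For $\delta>0$, set $\xi_\delta=\theta\,\delta\,p(d/\delta)$. Then
$$\Delta\xi_\delta=\delta^{-1}\theta\,\mathbb 1_{\{\delta<d<2\delta\}}+r_\delta,\qquad r_\delta\to\mathbb 1_{\{d>0\}}\Delta(\theta d)\ \text{ in }L^1\text{ as }\delta\to0 .$$
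Since $v$ is harmonic outside $\overline\Omega$, we have $\int v\Delta\xi_\delta=0$. Letting $\delta\to0$ gives
$$\int_{\partial\Omega}\theta\,v^*dS=-\int_{\{d>0\}}v\,\Delta(\theta d).$$

Now take $\delta=h/L$. The points at distance between $\ell$ and $2\ell$ from $L\Omega$ are covered by $C(L/\ell)^2$ balls to which Lemma 3.6 applies. Summing over dyadic $\ell$ between $h$ and $CL$,
$$\Big|\int v_L\Delta\xi_\delta\Big|=\frac{4\pi}L\Big|\int\xi_\delta(x/L)\rho_L(x)\,dx\Big|\le\frac C{L^2}\sum_\ell\ell\,\Big(\frac L\ell\Big)^2\ell^{1/5}\le Ch^{-4/5}.$$
The integral on the left is $J_{L,h}+\int v_Lr_{h/L}$. Letting $L\to\infty$ and using (4.12), we find
$$\Big|\int_{\partial\Omega}\theta\,\big(v^*-\overline{G_h}(\nu)\big)dS\Big|\le C\varepsilon(h).\tag{4.13}$$

As in Section 4.4, we apply (4.13) to rotated cubes. It shows that the continuous functions $\overline{G_h}$ converge uniformly to a function $\Phi\ge0$, which does not depend on $\Omega$ or on the charges $q_L$. For the given domain, (4.13) then yields $v^*=\Phi(\nu)$ almost everywhere.

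**Behavior at infinity.** Let $\overline\Omega\subset B(0,r_1/2)$. By Newton's theorem, the mean of $v_L$ on the sphere of radius $r\ge r_1$ is
$$c_L-\frac{q_L}{Lr}-\int_{|y|>Lr}\Big(\frac1{Lr}-\frac1{|y|}\Big)\rho_L(y)\,dy .\tag{4.14}$$
We show that the last integral, which is non-negative, tends to zero. If $c=0$, this holds because (4.14) is at least $-o(1)$ by Lemma 3.6.

Suppose that $c>0$. The minimum principle gives $v_L(x)\ge c_L-2Kr_1/|x|$ for $|x|\ge r_1$. Hence $U_L\ge c/2$ outside $B(0,r_2L)$, for some fixed $r_2>r_1$ and all large $L$. By Lemma 3.6, the shell $\{r_1L<|y|<2r_2L\}$ carries $O(L^{1/5})$ electrons. Apply (4.2) with $\chi=0$ in $B(0,r_2L)$ and $\chi=1$ outside $B(0,2r_2L)$. It shows that only $o(1)$ electrons lie beyond this shell, so the integral in (4.14) again tends to zero.

The spherical means of $v$ are therefore $c-\kappa/r$, and (2.2) gives
$$c=\int_{\partial\Omega}\Phi(\nu)\,d\omega_\Omega+\frac\kappa{{\rm Cap}(\Omega)} .$$
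Since the sequence was arbitrary, (3.4) holds uniformly in $q$.

Finally, $q\mapsto E(\Lambda_L,q)$ is convex. By (2.3) and the convexity of $\mathcal E_{\Lambda_L}$, the number $-\epsilon_F$ is a subgradient of this function. Integrating (3.4) with respect to $q$ gives (3.5). ∎
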